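\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathsf{T}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\title[Milnor fillable manifolds in higher dimensions]{Grafted singularities and\\ Milnor fillable manifolds in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{32S55, 32S25, 57R19, 53D10}
\keywords{isolated singularities, links, Milnor lattices, contact structures}

\begin{abstract}
Milnor showed that the boundary of an isolated hypersurface singularity of complex dimension $n$ is $(n-2)$-connected and bounds a parallelizable manifold. We prove the converse for every even $n\geq 4$ and for $n=3,7$. For the other odd $n\geq 5$ we prove it for manifolds whose homology has no element of order $4$. We also show that a simply connected $5$-manifold is the boundary of an isolated singularity if and only if it is almost contact. For even $n\geq 4$, every hypersurface boundary turns out to carry infinitely many Milnor fillable contact structures. The main tool is \emph{grafting}, an operation which builds from several hypersurface singularities a single one, whose boundary is the connected sum of theirs up to a homotopy sphere.
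\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $(\X,x)$ be a normal isolated singularity of complex dimension $n$. A small sphere centered at $x$ cuts $\X$ along a closed oriented $(2n-1)$-manifold $M(\X)$, its \emph{boundary} or \emph{link}. The complex tangencies form a contact structure $\xi(\X)$ on it. For a hypersurface $\{F=0\}\subset\C^{n+1}$ we write $M(F)$. We use the terminology of Caubel, N\'emethi and Popescu-Pampu \cite{CNP}.

\begin{definition}
An oriented manifold, respectively a contact manifold, is \emph{Milnor fillable} if it is isomorphic to some $M(\X)$, respectively to some $(M(\X),\xi(\X))$.
\end{definition}

In real dimension $3$ the picture is complete. The Milnor fillable manifolds are the negative definite plumbings \cite{Gr}, and each has exactly one Milnor fillable contact structure up to contactomorphism \cite{CNP}. The authors of \cite{CNP} single out classification as the basic problem, and point out the lack of criteria for Milnor fillability in higher dimensions. The question of which manifolds are links is also the subject of Koll\'ar's survey \cite{Ko13}.

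For hypersurfaces, two necessary conditions go back to Milnor \cite{Mi}: the manifold $M(F)$ is $(n-2)$-connected, and it bounds a parallelizable manifold. Hamm \cite{Ha} extended them to complete intersections. Our main result says that they are \emph{sufficient}.

\begin{theorem}\label{mthm}
Let $n\geq 3$ and let $M$ be a closed oriented smooth manifold of dimension $2n-1$. If $n$ is odd and different from $3$ and $7$, assume that $H_{n-1}(M;\Z)$ has no element of order $4$. The following are equivalent:

1) $M$ is the boundary of an isolated hypersurface singularity;

2) $M$ is the boundary of an isolated complete intersection singularity;

3) $M$ is $(n-2)$-connected and bounds a parallelizable manifold.
\end{theorem}

In dimension $5$ we can treat arbitrary singularities.

\begin{theorem}\label{five}
A closed simply connected $5$-manifold is Milnor fillable if and only if it is almost contact, that is, if and only if its integral Stiefel--Whitney class $W_3$ vanishes.
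\end{theorem}

The uniqueness theorem of \cite{CNP} fails for most of these manifolds.

\begin{theorem}\label{many}
Each of the following manifolds carries infinitely many pairwise non-isomorphic Milnor fillable contact structures:

1) every manifold as in theorem \ref{mthm}, 3), for $n\geq 4$ even;

2) every closed simply connected almost contact $5$-manifold with $b_2>0$.
\end{theorem}

We add a few comments.

\vspace{2mm}

\noindent (i)\ For homotopy spheres, theorem \ref{mthm} is Brieskorn's theorem \cite{Br}. Many further manifolds have been realized by weighted homogeneous singularities (see \cite{BG}), and Durfee \cite{Du77} explained how to recognize $M(F)$ from the Milnor lattice. In another direction, Kapovich and Koll\'ar \cite{KK} realized every finitely presented group as the fundamental group of a link. We know of no earlier converse to Milnor's theorem beyond the case of spheres.\\
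(ii)\ Weighted homogeneous singularities cannot suffice. By Koll\'ar \cite{Ko06}, the simply connected spin $5$-manifold with $H_2=(\Z/3)^2\oplus(\Z/9)^2$ has no circle action without fixed points. By theorem \ref{mthm} it bounds a hypersurface singularity.\\
(iii)\ For even $n\geq 4$ and for $n=3,7$, the boundaries of hypersurface singularities are therefore closed under connected sum and under reversal of orientation. For $n=2$, on the contrary, all links are irreducible \cite{Ne}.\\
(iv)\ Infinite families of Milnor fillable structures were known on particular manifolds, notably on spheres \cite{Mo,Us}. We distinguish ours by Morita's invariant \cite{Mo} in case 1) and by the Chern class in case 2).\\
(v)\ For odd $n\neq 3,7$ our answer is not complete. Theorem \ref{precise} is somewhat stronger than theorem \ref{mthm} and realizes all the possible homology groups, but it leaves out the \emph{exceptional} lattices of definition \ref{exc}. We do not know whether the corresponding manifolds are all links.

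\medskip

Section \ref{lat} recalls how to translate the problem into one about lattices, considered up to unimodular summands. Section \ref{graft} contains the main construction. We start from a weighted homogeneous polynomial $f(x,v)+y_1^p+y_2^q$ which is singular along some curves. Along each curve we insert a prescribed isolated singularity, at a very small scale. The Milnor lattice of the result is the sum of those of the inserted singularities and of a unimodular lattice (theorem \ref{grafting}).

Three classical ideas enter here. The perturbation is of the type introduced by Iomdin \cite{Io}. The coprime exponents $p,q$ make all unwanted homology disappear, as in \cite{Br}. The effect on the boundary is a higher-dimensional relative of splicing \cite{EN}.

In section \ref{constr} we find enough singularities to insert, and we prove theorem \ref{mthm}. Theorems \ref{five} and \ref{many} are proved in section \ref{contact}. Section \ref{persp} lists open questions.

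\section{Lattices and highly connected manifolds}\label{lat}

Fix $n\geq 3$. An \emph{$n$-lattice} is a free $\Z$-module $\Lambda$ of finite rank with a bilinear form $x\cdot y$, possibly degenerate. The form is symmetric and even if $n$ is even, and alternating if $n$ is odd. If $n$ is odd and different from $3,7$, the lattice also carries a function $\psi:\Lambda\to\Z/2$ such that
$$\psi(x+y)=\psi(x)+\psi(y)+x\cdot y .$$
For the other values of $n$, all statements about $\psi$ are to be ignored.

A unimodular lattice is \emph{hyperbolic} if the form and $\psi$ vanish on a direct summand of half its rank. Such a lattice is determined by its rank. We write $\Lambda\sim\Lambda'$ if $\Lambda\oplus U\simeq\Lambda'\oplus U'$ for some unimodular $U,U'$.

Let $\mathcal{H}_n$ be the class of compact oriented parallelizable $(n-1)$-connected $2n$-manifolds with $(n-2)$-connected boundary. For $W\in\mathcal{H}_n$, the group $H_n(W)$ is an $n$-lattice. Here $\psi(x)$ records whether an embedded sphere representing $x$ has non-trivial normal bundle. By surgery below the middle dimension, every manifold satisfying condition 3) of theorem \ref{mthm} bounds a member of $\mathcal{H}_n$.

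\begin{theorem}[Wall \cite{Wa62}, Kervaire--Milnor \cite{KM}]\label{wall}
Every $n$-lattice $\Lambda$ comes from a member of $\mathcal{H}_n$, unique up to diffeomorphism. Its boundary $M_\Lambda$ satisfies
$$M_{\Lambda\oplus\Lambda'}=M_\Lambda\,\#\,M_{\Lambda'},\qquad H_{n-1}(M_\Lambda)=\coker(\Lambda\to\Lambda^*).$$
If $U$ is unimodular, then $M_U$ lies in the finite cyclic group $bP_{2n}$ of homotopy spheres which bound parallelizable manifolds. It equals $\sign(U)/8$ times a fixed generator for $n$ even, and $\mathrm{Arf}(U)$ times a generator for $n$ odd. The groups $bP_6$ and $bP_{14}$ are trivial.\hfill\qed
\end{theorem}

In particular, if $\Lambda\sim\Lambda'$, then $M_\Lambda$ and $M_{\Lambda'}$ differ by an element of $bP_{2n}$. For even $n$ the relation $\sim$ is described by discriminant forms.

\begin{theorem}[\cite{Wa63}, \cite{Du77}, {\cite[1.3.1 and 1.8.1]{Ni}}]\label{disc}
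Two even lattices are equivalent under $\sim$ if and only if their radicals have the same rank and their quotients by the radicals have isomorphic discriminant quadratic forms. Every discriminant quadratic form is an orthogonal sum of those of the $\ell$-adic lattices
$$\langle u\ell^k\rangle\quad(\ell\text{ prime},\ u\in\Z_\ell^*),\qquad
2^k\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad 2^k\begin{pmatrix}2&1\\1&2\end{pmatrix}\qquad(k\geq 1).$$
\hfill\qed
\end{theorem}

Now let $n$ be odd. By the normal form of alternating forms, $\Lambda$ is an orthogonal sum of lattices of rank one and of planes $P_m$, where $P_m$ has a basis $e,f$ with $e\cdot f=m\geq 1$. Write $Z_\epsilon$ for the lattice of rank one on whose generator $\psi$ takes the value $\epsilon$. For even $m$ the function $\psi$ is linear on $P_m$. There are then two isomorphism classes: $P_m^0$, on which $\psi$ vanishes, and $P_m^1$.

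\begin{definition}\label{exc}
An $n$-lattice $\Lambda$ is \emph{exceptional} if $n$ is odd and different from $3,7$, and $\psi$ vanishes on $\rad\Lambda$ but not on $\{x\,:\,x\cdot\Lambda\subset 4\Z\}$.
\end{definition}

\begin{lemma}\label{skew}
Let $n$ be odd.

1) For odd $m$, the class of $P_m$ under $\sim$ does not depend on $\psi$.

2) A non-exceptional lattice is an orthogonal sum of lattices of the types $Z_0$, $Z_1$, $P_m$ with $m$ odd, $P_m^0$ with $m$ even, and $P_m^1$ with $m\equiv 2\bmod 4$.

3) If $H_{n-1}(M_\Lambda)$ has no element of order $4$, then $\Lambda$ is not exceptional.
\end{lemma}

\begin{proof}
1) Add a hyperbolic plane with a basis $u,w$ such that $u\cdot w=1$ and $\psi(w)=1$. The sum splits again, into the plane spanned by $e,\,f-mw$ and the unimodular plane spanned by $u+e,\,w$. Since $\psi(f-mw)=\psi(f)+1$, we can change $\psi(f)$ at will, and likewise $\psi(e)$.

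2) Suppose that $\psi(z)=1$ for some $z\in\rad\Lambda$. Adding $z$ to basis vectors where needed, we make $\psi$ vanish on the basis of each plane. If there is no such $z$, then by hypothesis $\psi$ vanishes on all the planes with $4\mid m$.

3) In this case $x\cdot\Lambda\subset 4\Z$ implies $x\in\rad\Lambda+2\Lambda$.
\end{proof}

Let $F:(\C^{n+1},0)\to(\C,0)$ have an isolated singularity. Its Milnor fiber belongs to $\mathcal{H}_n$, and the corresponding lattice is the \emph{Milnor lattice} $\Lambda(F)$. Thus $M(F)=M_{\Lambda(F)}$. We use the same notation for functions of fewer variables. The following facts are standard (see \cite{Mi}, \cite{Du74}, \cite{AGV}).

$\bullet$ $\Lambda(F)$ carries a monodromy $\T_F$ and a unimodular $\T_F$-invariant Seifert form $S_F$. The intersection form is $\pm(S_F+(-1)^nS_F^{\,t})$, and $\psi(x)=S_F(x,x)\bmod 2$.

$\bullet$ The map $\Lambda(F)\to\Lambda(F)^*$ has the same kernel as $\T_F-1$, and an isomorphic cokernel.

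$\bullet$ (Thom--Sebastiani.) For a sum of functions in separate variables, the monodromy is the tensor product of the monodromies. The same holds for the Seifert form, up to sign. In particular, adding two squares changes $\Lambda(F)$ at most by a sign.

\medskip

Call a root of unity \emph{composite} if its order is divisible by two distinct primes. Its cyclotomic polynomial then takes the value $1$ at $1$. So if all the eigenvalues of an automorphism $\gamma$ of a free $\Z$-module are composite, $1-\gamma$ has an inverse in $\Z[\gamma]$.

\begin{lemma}\label{unit}
Let $g=y_1^p+y_2^q$, with $p,q\geq 2$ coprime. If $d$ is prime to $pq$, the eigenvalues of $\T_g^{\,d}$ are composite. If $h(x)$ has an isolated singularity and is weighted homogeneous of degree prime to $pq$, for integer weights, then the intersection form of $h+g$ is unimodular.
\end{lemma}

\begin{proof}
The order of each eigenvalue of $\T_g$ is divisible by a prime factor of $p$ and by a prime factor of $q$. This remains true after raising it to a power prime to $pq$, or after multiplying it by a root of unity of order prime to $pq$.
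\end{proof}

\section{Grafting of singularities}\label{graft}

Throughout this section $g(y)=y_1^p+y_2^q$ is as in lemma \ref{unit}. The coordinates of $\C^{n+1}$ are $x=(x_1,\dots,x_{n-2})$, $y=(y_1,y_2)$ and $v$.

\subsection*{A. Blocks, stocks and grafts.}
Let $h(x)$ be a polynomial with an isolated singular point at $0$, weighted homogeneous of degree $a$ for positive integer weights $a_1,\dots,a_{n-2}$. The \emph{weight} of a monomial $x^\kappa y^\lambda$ is
$$\sum_j\frac{\kappa_ja_j}{a}+\frac{\lambda_1}{p}+\frac{\lambda_2}{q}.$$
The monomial is \emph{low} if its weight is less than $1$.

\begin{definition}
A \emph{block over $g$ with base $h$} is a polynomial
$$B=h(x)+g(y)+R(x,y,v)$$
with an isolated singularity at $0$, such that the degree $a$ of $h$ is prime to $pq$, and $R$ is a combination of low monomials with coefficients in $v\,\C[v]$.
\end{definition}

\begin{definition}
A \emph{stock of order $K$} for the bases $h_1,\dots,h_s$ is a polynomial $f(x,v)$ such that:

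$\bullet$ $f$ is weighted homogeneous of a degree $d$ prime to $pq$, where the $x_j$ have positive integer weights $w_j$ and $v$ has weight $1$;

$\bullet$ $f(x,0)$ has an isolated singularity;

$\bullet$ the hypersurface $\{f(X,1)=0\}\subset\C^{n-2}$ has exactly $s$ singular points $c_1,\dots,c_s$, and $f(c_i+\xi,1)\equiv h_i(\xi)\bmod(\xi)^K$.
\end{definition}

\begin{lemma}\label{stocks}
Stocks exist for any bases and any $K\geq 2$.
\end{lemma}

\begin{proof}
Choose distinct points $c_i$ and a large integer $d$ prime to $pq$. The polynomials of degree $d$ with the prescribed jets span a linear system on $\PP^{n-2}$ whose only base points are the $c_i$. By Bertini's theorem, a general such polynomial defines a hypersurface which is smooth away from the $c_i$ and transversal to the hyperplane at infinity. Take for $f$ its homogenization.
\end{proof}

Let $B_i=h_i+g+R_i$, for $1\leq i\leq s$, be blocks over $g$. Denote by $a^{(i)}$ and $a^{(i)}_j$ the degree and the weights of $h_i$, and let $f$ be a stock of order $K$. Choose polynomials $\chi_i(X)$ with $\sum\chi_i=1$ such that $\chi_i-1$ vanishes to order $K$ at $c_i$, and $\chi_i$ vanishes to order $K$ at the other $c_j$. Choose also an integer $D>d$ with
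\begin{equation}\label{congr}
D\equiv 0\bmod pq,\qquad D\equiv d\bmod a^{(i)}\quad\text{for all }i.
\end{equation}
There are arbitrarily large solutions, since the $a^{(i)}$ are prime to $pq$.

For $v\neq 0$ put $X_j=x_j/v^{w_j}$. The \emph{$i$-th chart} is the system of coordinates $(\xi^{(i)},\eta,v)$ on $\{v\neq 0\}$ given by
$$X_j=c_{ij}+v^{(D-d)a^{(i)}_j/a^{(i)}}\,\xi^{(i)}_j,\qquad y_1=v^{D/p}\eta_1,\qquad y_2=v^{D/q}\eta_2 .$$
All the exponents are integers, by \eqref{congr}. We omit the superscript of $\xi$ when the chart is fixed.

Let $\sigma=(\sigma_1,\dots,\sigma_s)$, where $\sigma_i(\xi,\eta,v)$ is a combination of low monomials (relative to $h_i$) with coefficients in $\C[v]$. Set
\begin{equation}\label{Fsigma}
F_\sigma:=f(x,v)+g(y)+v^D\sum_{i=1}^s\chi_i(X)\,\sigma_i(\xi^{(i)},\eta,v).
\end{equation}
The \emph{graft} of $B_1,\dots,B_s$ on $f$ is the function $F:=F_\sigma$ obtained for $\sigma_i=R_i$.

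\begin{theorem}\label{grafting}
Let $B_1,\dots,B_s$ be blocks over $g$, let $K$ be large enough, and let $f$ be a stock of order $K$ for their bases. For every large enough $D$ satisfying \eqref{congr}, the graft $F$ is a polynomial with an isolated singularity at $0$, and
$$\Lambda(F)\simeq\Lambda(B_1)\oplus\dots\oplus\Lambda(B_s)\oplus U .$$
Here $U$ is a unimodular lattice which depends only on $f$, $g$ and $D$.
\end{theorem}

The proof fills the rest of the section. The fibers of $v$ on $\{B_i=0\}$ are smooth near the origin, except at the origin itself. So by the \L ojasiewicz inequality we may take $K$ so large that, near $0$,
\begin{equation}\label{loj}
|B_i(\xi,\eta,u)|+\|\partial_{\xi,\eta}B_i(\xi,\eta,u)\|\geq\|(\xi,\eta,u)\|^{K-1}.
\end{equation}
We also require that $K\geq 2a^{(i)}$, and that $B_i$ and $h_i+g$ be $(K-1)$-determined.

\subsection*{B. The singular fibers of $v$.}
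Give $x_j,y_1,y_2,v$ the weights $w_j,d/p,d/q,1$. Then $f+g$ is weighted homogeneous of degree $d$.

\begin{lemma}\label{formal}
For $D$ large enough and any $\sigma$:

1) $F_\sigma-f-g$ is a polynomial divisible by $v$, and all its monomials have weighted degree greater than $d$;

2) in the $i$-th chart one has
$$v^{-D}F_\sigma=h_i(\xi)+g(\eta)+\sigma_i(\xi,\eta,v)+E,$$
where $E$ is a polynomial in the ideal $v\cdot(\xi)^K$ whose coefficients are affine functions of those of $\sigma$.
\end{lemma}

\begin{proof}
1) Let $\xi^\kappa\eta^\lambda$ be a low monomial of weight $\omega$, and let $\omega_1$ be the weight of $\xi^\kappa$. Then
$$v^D\chi_i(X)\,(\xi^{(i)})^\kappa\eta^\lambda=v^{D(1-\omega)+d\omega_1}\,\chi_i(X)\,(X-c_i)^\kappa y^\lambda .$$
For large $D$, the power of $v$ exceeds the denominators coming from $X$. The weighted degree of this expression is $d+(D-d)(1-\omega)>d$. There are only finitely many low monomials, so the bound on $D$ does not depend on $\sigma$.

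2) Since $K\geq 2a^{(i)}$, a polynomial in $X$ vanishing to order $K$ at $c_i$ becomes, in the $i$-th chart, an element of $v^{2(D-d)}(\xi)^K$. Apply this to $f(X,1)-h_i(X-c_i)$, which occurs in $v^{-D}F_\sigma$ with the factor $v^{d-D}$. Apply it also to $\chi_i-1$ and to the $\chi_j$ with $j\neq i$. Finally, $\sigma_j(\xi^{(j)},\eta,v)$ has a pole of order less than $D-d$ along $v=0$ in the $i$-th chart, because its monomials are low.
\end{proof}

Fix a closed Milnor ball $\B\subset\C^n$ for $f(x,0)+g(y)$, and consider the fibers
$$\Phi_v:=\{F_\sigma(\cdot,\cdot,v)=0\}\cap\B .$$
By the lemma, $\Phi_0$ does not depend on $\sigma$. For small $v$, the fiber $\Phi_v$ is transversal to $\partial\B$.

Fix also closed Milnor balls $\B_i$ for the functions $h_i+g$ of $(\xi,\eta)$, so small that \eqref{loj} holds on them for small $u$. Through the charts we view them as subsets of $\B\times\{v\}$. For small $v\neq 0$ they are disjoint.

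Let $\mu_i$ be the Milnor number of $h_i+g$. Let $\mathcal{S}_i$ be a small closed ball about $0$ in the vector space spanned by the low monomials. We choose it so that for every $\varsigma\in\mathcal{S}_i$ the function $h_i+g+\varsigma$ has $\mu_i$ critical points in the interior of $\B_i$, counted with multiplicity, and none on $\partial\B_i$, and so that its zero set is transversal to $\partial\B_i$.

\begin{lemma}\label{local}
Let $\sigma$ vary in a compact family, of bounded degree, with $\sigma_i(\cdot,\cdot,0)\in\mathcal{S}_i$. There is an $\varepsilon>0$ such that, for $0<|v|\leq\varepsilon$, all the singular points of $\Phi_v$ lie in the balls $\B_i$.
\end{lemma}

\begin{proof}
Consider a sequence of singular points $z_k\in\Phi_{v_k}$, with $0\neq v_k\to 0$ and $\sigma$ depending on $k$. It suffices to find a subsequence contained in one of the $\B_i$. Since $\Phi_0$ is smooth away from the origin, $z_k\to 0$.

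Use the weighted action of $\mathbb{R}_{>0}$ to move $(z_k,v_k)$ to the unit sphere, and pass to a limit $(x,y,v)$. By \ref{formal}, 1), the function $f+g$ and its derivatives in $x$ and $y$ vanish at this point. As $f(x,0)+g(y)$ has an isolated singularity, $v\neq 0$. Hence $y=0$ and $X=c_i$ for some $i$.

Put $Y=(y_1/v^{d/p},y_2/v^{d/q})$, for any determination of the roots. We have shown that a subsequence of $z_k$ tends to $(c_i,0)$ in the coordinates $(X,Y)$. In these coordinates $v_k^{-d}F_\sigma(\cdot,\cdot,v_k)$ converges locally uniformly to
$$P(X,Y):=f(X,1)+g(Y),$$
whose Milnor number at $(c_i,0)$ is $\mu_i$. So for large $k$ the function $F_\sigma(\cdot,\cdot,v_k)$ has exactly $\mu_i$ critical points in a fixed small neighborhood of $(c_i,0)$. The ball $\B_i$ shrinks to $(c_i,0)$ in the coordinates $(X,Y)$, and by \ref{formal}, 2), it already contains $\mu_i$ critical points. Therefore it contains $z_k$.
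\end{proof}

We now move the blocks away from the origin. Let $F^t$ be the function $F_\sigma$ obtained for
$$\sigma_i(\xi,\eta,v)=R_i(\xi,\eta,v-t).$$
Thus $F^0=F$.

\begin{lemma}\label{split}
There is an $\varepsilon>0$ such that, for $|t|\leq\varepsilon$ and $0<|v|\leq\varepsilon$, the fiber $\Phi_v$ of $F^t$ is smooth unless $v=t$. For $v=t\neq 0$ it is singular exactly at the centers of the balls $\B_i$. At the $i$-th center, the hypersurface $\{F^t=0\}$ is isomorphic to $\{B_i=0\}$ and the fiber has Milnor number $\mu_i$.
\end{lemma}

\begin{proof}
By \ref{local} it is enough to work in $\B_i$, where the equation is
$$B_i(\xi,\eta,v-t)+E=0 .$$
There $|E|+\|\partial_{\xi,\eta}E\|\leq C|v|\,\|\xi\|^{K-1}$, with $C$ independent of $t$. If $C\varepsilon<1$, inequality \eqref{loj} forces $\xi=\eta=0$ and $v=t$ at any singular point of a fiber. The last assertions follow from finite determinacy, since $E\in(\xi)^K$.
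\end{proof}

In particular, $F$ and all the $F^t$ have an isolated singularity at the origin.

\subsection*{C. The Milnor lattice of a graft.}
A smooth fiber $\Phi=\Phi_v$ is a Milnor fiber of $f(x,0)+g(y)$, and $\Phi\cap\B_i$ is a Milnor fiber of $h_i+g$. By \ref{unit}, the groups
$$H:=H_{n-1}(\Phi),\qquad H_i:=H_{n-1}(\Phi\cap\B_i)$$
have unimodular intersection forms $\langle\cdot,\cdot\rangle$. Hence $N:=H_1\oplus\dots\oplus H_s$ is an orthogonal direct summand of $H$.

Let $\Psi:=f+g+cv^D$. This is the function $F_\sigma$ for which every $\sigma_i$ equals a small constant $c\neq 0$. By weighted homogeneity, the choice of $c$ plays no role.

\begin{lemma}\label{reference}
1) For small $t\neq 0$, the Milnor lattice $\Lambda'$ of $F^t$ at the origin is isomorphic to $\Lambda(\Psi)$.

2) The radical of $\Lambda(\Psi)$ has the same rank as $N$, the function $\psi$ vanishes on it, and $\Lambda(\Psi)/\rad\Lambda(\Psi)$ is unimodular.
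\end{lemma}

\begin{proof}
1) The $\varsigma\in\mathcal{S}_i$ for which $\{h_i+g+\varsigma=0\}\cap\B_i$ is singular form a proper analytic subset. It contains neither $R_i(\cdot,\cdot,-t)$ nor $c$. So we can join $R_i(\xi,\eta,v-t)$ to $c$ by a path of polynomials $\sigma_i$ whose values at $v=0$ lie in $\mathcal{S}_i$ and avoid this subset.

By \ref{formal}, 2), and \ref{local}, there is an $\varepsilon'>0$ such that along the whole path the fibers over $0<|v|\leq\varepsilon'$ are smooth. The Milnor fibers at the origin can therefore all be taken in $\B\times\{|v|\leq\varepsilon'\}$ (see \cite{Le}), and they form a locally trivial family.

2) The function $v$ defines an open book on $M(\Psi)$ with page $\Phi$. Let $\rho$ be its monodromy on $H$. Since $H$ is unimodular, the cokernel of the variation is that of $\rho-1$, so
$$H_{n-1}(M(\Psi))\simeq\coker(\rho-1).$$
In the $i$-th chart, the family $\Phi_v\cap\B_i$ extends smoothly over $v=0$, by \ref{formal}, 2). So $\rho$ is the identity on $N$.

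Let $\gamma(y_1,y_2)=(e^{2\pi i/p}y_1,e^{2\pi i/q}y_2)$. It preserves $\Psi$, and it acts as $1\otimes\T_g$ both on $H$ and on $\Lambda(\Psi)$. In the coordinates $(X,Y)$, the fiber $\Phi_v$ is a deformation retract of the affine hypersurface $\{P=-cv^{D-d}\}$. Specialization to $\{P=0\}$ identifies $H/N$ with $H_{n-1}(\{P=0\})$. When $v$ turns once around $0$, the determination of $Y$ changes by $\gamma^{-d}$. Hence $\rho$ acts on $H/N$ as $\gamma^d$, and by \ref{unit} the map $\rho-1$ is invertible on $H/N$.

As $\rho$ preserves the splitting $H=N\oplus N^\perp$, we get $\coker(\rho-1)\simeq N$. So the cokernel of $\Lambda(\Psi)\to\Lambda(\Psi)^*$ is free of the same rank as $N$. This proves the first and the last assertion.

Finally, $\psi$ is linear and $\gamma$-invariant on the radical, so it vanishes on $(1-\gamma)\rad\Lambda(\Psi)$. By \ref{unit}, this is the whole radical.
\end{proof}

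\begin{proof}[Proof of Theorem \ref{grafting}]
Take $\varepsilon$ small, as in \ref{split}, and put $\Delta=\{|v|\leq\varepsilon\}$. For $|t|\leq\varepsilon/2$, the hypersurfaces $\{F^t=0\}\cap(\B\times\Delta)$ are smooth along the boundary and transversal to it. Fix $t=\varepsilon/2$. A small smoothing $W$ of this member of the family is then a Milnor fiber of $F$.

Let $\Delta'$ and $\Delta''$ be the closed discs of radius $\varepsilon/4$ centered at $0$ and at $t$. They touch at one point. The manifold $W$ retracts onto the union of its parts $W'$ and $W''$ lying over these discs, and $W'\cap W''=\Phi$ is a smooth fiber.

The part $W'$ is a Milnor fiber of $F^t$ at the origin. So $H_n(W')=\Lambda'$ and $H_{n-1}(W')=0$.

The part $W''$ contains disjoint Milnor fibers of $B_1,\dots,B_s$. Collapsing each of them to a point gives a space homotopy equivalent to $\Phi_t$, which has no homology above degree $n-1$. Therefore
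$$H_n(W'')=\textstyle\bigoplus_i\Lambda(B_i),\qquad H_{n-1}(W'')=H_{n-1}(\Phi_t).$$
The $i$-th singular point of $\Phi_t$ has the full Milnor number $\mu_i$, so its vanishing cycles span $H_i$. Thus the kernel of $H\to H_{n-1}(W'')$ is $N$. The Mayer--Vietoris sequence now reads
\begin{equation}\label{MV}
0\longrightarrow\Lambda'\oplus\textstyle\bigoplus_i\Lambda(B_i)\longrightarrow\Lambda(F)\stackrel{\partial}{\longrightarrow}N\longrightarrow 0 .
\end{equation}
The first map preserves the form and $\psi$, since it is induced by embeddings of disjoint Milnor fibers.

In the $i$-th chart, the family $\Phi_v\cap\B_i$ is smooth over the whole disc $\Delta'$. So the monodromy along $\partial\Delta'$ fixes every $z\in N$, and transporting $z$ along this circle sweeps out a class $\tau(z)\in\Lambda'$. Push the circle slightly into $\Delta'$. A class $\lambda\in\Lambda(F)$ crosses the resulting tube in a single fiber, along $\partial\lambda$. Hence
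\begin{equation}\label{tube}
\tau(z)\cdot\lambda=\pm\langle z,\partial\lambda\rangle .
\end{equation}
Since $\partial$ is onto and $N$ is unimodular, $\tau$ is injective and its image $T$ is primitive. By \eqref{tube}, $T\subset\rad\Lambda'$. By \ref{reference} the ranks agree, so $T=\rad\Lambda'$, and $\psi$ vanishes on $T$.

Choose a submodule $T'\subset\Lambda(F)$ which $\partial$ maps isomorphically onto $N$. By \eqref{tube}, the sublattice $T+T'$ is unimodular and hyperbolic. Its orthogonal complement is isomorphic to $T^\perp/T$. By \eqref{MV} and \eqref{tube},
$$T^\perp/T=(\Lambda'/\rad\Lambda')\oplus\textstyle\bigoplus_i\Lambda(B_i).$$
The theorem follows from \ref{reference}, with $U$ the sum of $\Lambda(\Psi)/\rad\Lambda(\Psi)$ and of the hyperbolic lattice of rank $2\,\mathrm{rk}\rad\Lambda(\Psi)$.
\end{proof}

\section{Construction of a hypersurface with prescribed boundary}\label{constr}

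To apply theorem \ref{grafting} we need enough blocks over one and the same $g$.

\subsection*{A. Blocks for odd $n$.}
Let $p$ and $q$ be odd primes with $q>4p$, and put $Q=x_2^2+\dots+x_{n-2}^2$ (so $Q=0$ for $n=3$). Consider the polynomials
\begin{align*}
C_e&:=x_1^2+Q+g(y)+v(y_1-y_2^e),&&e=1,2,3,4,\\
B_{m,r}&:=x_1^m+Q+g(y)+vy_1y_2+v^r,&&m\geq 2,\ r\geq 5\text{ odd},\ \gcd(m,pqr)=1 .
\end{align*}
They are blocks over $g$.

\begin{proposition}\label{oddblocks}
Let $n\geq 3$ be odd.

1) $\Lambda(C_2)\sim Z_1$ and $\Lambda(C_4)\sim Z_0$. The lattices $\Lambda(C_1)$ and $\Lambda(C_3)$ are unimodular, with different Arf invariants.

2) $\Lambda(B_{m,r})\sim P_m$. For even $m$, one gets $P_m^1$ if both $m$ and $\nu:=pqr-pq-qr-rp$ are congruent to $2$ modulo $4$, and $P_m^0$ otherwise. Each of the two classes $0$ and $2$ modulo $4$ is attained by $\nu$ for suitable $r$.
\end{proposition}

\begin{proof}
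1) Put $y'=y_1-y_2^e$. Then $C_e=x_1^2+Q+y_2^{ep}+y_2^q+y'v'$ for a new coordinate $v'$. Since $ep<q$, this is a singularity of type $A_{k-1}$ with $k=ep$. Its lattice has a basis $\delta_1,\dots,\delta_{k-1}$ forming a chain, with $\psi(\delta_j)=1$.

For odd $k$ this lattice is unimodular, and its Arf invariant vanishes exactly when $k\equiv\pm1\bmod 8$ (see \cite{Br}). This holds for exactly one of $p$ and $3p$. For even $k$ the radical is generated by
\begin{equation}\label{radvec}
\delta:=\delta_1+\delta_3+\dots+\delta_{k-1},
\end{equation}
the quotient is unimodular, and $\psi(\delta)=k/2\bmod 2$.

2) The function $G=y_1^p+y_2^q+v^r+vy_1y_2$ is the cusp singularity of type $T_{p,q,r}$. Its monodromy $\T$ has characteristic polynomial
$$(t-1)^2\cdot\frac{t^p-1}{t-1}\cdot\frac{t^q-1}{t-1}\cdot\frac{t^r-1}{t-1}.$$
Its Milnor lattice is the sum of a radical of rank one and of a lattice of determinant $\pm\nu$ (see \cite{Ga}).

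The Milnor lattice of $x_1^m$ is the cyclic module $A=\Z[t]/(1+t+\dots+t^{m-1})$. By the Thom--Sebastiani theorem,
$$H_{n-1}(M(B_{m,r}))\simeq\Lambda(G)/(1+\T+\dots+\T^{m-1})\Lambda(G).$$
Since $m$ is prime to $pqr$, this group has order $m^2$.

Let $\ell$ be a prime dividing $m$. Then $\Lambda(G)\otimes\Z_\ell=L\oplus L'$, where $L$ is the part of rank two on which $\T$ is unipotent. This splitting is orthogonal for the Seifert form, and $L'$ contributes nothing to the cokernel. So the $\ell$-part of the cokernel has at most two generators. The torsion cokernel of an alternating form is a sum of two isomorphic groups, so ours is $(\Z/m)^2$. Therefore $\Lambda(B_{m,r})$ is the sum of $P_m$ and of a unimodular lattice.

Now let $m$ be even and take $\ell=2$. We must compute $\psi$ on the radical of the reduction modulo $2$, and this radical lies in the reduction of $L\otimes A$. The intersection form is unimodular on $L'$. So on $L$ it is $\langle 0\rangle\oplus\langle u\nu\rangle$, with $u\in\Z_2^*$. The number $\nu$ is even, hence the Seifert form $S_L$ of $L$ is symmetric modulo $2$.

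Consequently the intersection form of $L\otimes A$ is $S_L\otimes(S_A+S_A^{\,t})$ modulo $2$. Its radical consists of the vectors $z\otimes\delta$, with $\delta$ as in \eqref{radvec} for $k=m$. On these,
$$\psi(z\otimes\delta)=S_L(z,z)\,S_A(\delta,\delta)=\frac{z\cdot z}{2}\cdot\frac{m}{2}\pmod 2 .$$
This is non-zero for some $z$ exactly when $\nu\equiv m\equiv 2\bmod 4$.

Finally, $\nu=r(pq-p-q)-pq$, and $pq-p-q$ is odd. So the two odd classes of $r$ modulo $4$ give the two even classes of $\nu$.
\end{proof}

\subsection*{B. Blocks for even $n$.}
We first work with surface singularities. Call a polynomial with an isolated singularity \emph{elementary} if it has the form
$$z_1^m+z_2^b+R(z_1,z_2,v),\qquad m,b\geq 2\text{ coprime},$$
where $R$ is a combination, with coefficients in $v\,\C[v]$, of monomials $z_1^iz_2^j$ such that $i/m+j/b<1$.

For example, $G_j:=z_1^2+z_2^3+v^{6j-1}$ is elementary. Its lattice is unimodular, of rank $12j-4$ and signature $-8j$ (see \cite{Br}).

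\begin{lemma}\label{elementary}
Every even lattice is equivalent under $\sim$ to a sum of Milnor lattices of elementary polynomials.
\end{lemma}

\begin{proof}
We use theorem \ref{disc}. The cusp $z_1^2+z_2^3+vz_1z_2+v^7$ is elementary. Its lattice is the sum of a radical of rank one and of a unimodular lattice \cite{Ga}. It remains to realize the basic discriminant forms.

Let $m=\ell^k$ be a prime power, and consider
$$G=z_1^m+z_2^b+C(z_2,v),\qquad C=v\,(z_2^\theta+v^{c-1}).$$
Here $b$ is a large prime, and $(\theta,c)$ is one of the following pairs:

$\bullet$ $\ell$ is odd, $\theta$ is any positive integer prime to $\ell$, and $c=2$;

$\bullet$ $\ell=2$, $\theta$ is any positive odd integer, and $c=3$;

$\bullet$ $\ell=2$, $\theta=2$, and $c=3$ or $7$.

\noindent The polynomial $G$ is elementary. By finite determinacy, it is equivalent to $z_1^m+C$. The curve $C$ is weighted homogeneous, of degree $\theta c$ in the first two cases and of degree $c$ in the third. So the order of $\T_C$ is prime to $\ell$.

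Every eigenvalue of $\T_G$ has order divisible by $\ell$. Hence $\Lambda(G)$ is non-degenerate, and unimodular at all the other primes. Write $\Lambda(C)\otimes\Z_\ell=L\oplus L'$, where $L$ is the invariant part of $\T_C$. This splitting is orthogonal for the Seifert form. On the summand of $\Lambda(G)\otimes\Z_\ell$ coming from $L'$, the map $\T_G-1$ is invertible. So this summand is unimodular.

The module $L$ is spanned by the boundary components of the Milnor fiber of $C$, whose sum is zero. The Seifert form $S_L$ is symmetric and is given, up to sign, by their linking numbers. The summand coming from $L$ is therefore $\pm S_L\otimes A_{m-1}$, where $A_{m-1}$ is the root lattice. Over $\Z_\ell$, the latter is the sum of a unimodular lattice and of $\langle u_0m\rangle$, for some unit $u_0$. Thus $\Lambda(G)$ has the discriminant form of the $\ell$-adic lattice $\pm u_0m\,S_L$.

In the first two cases, $C$ has two branches with linking number $\theta$, so $S_L=\langle\pm\theta\rangle$. As $\theta$ runs through all the square classes of $\Z_\ell^*$, we obtain all the lattices $\langle u\ell^k\rangle$.

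In the third case, $C$ has three branches, with linking numbers $1$, $1$ and $j=(c-1)/2$. So
$$S_L=\pm\begin{pmatrix}j+1&-j\\-j&j+1\end{pmatrix},$$
which is even and has determinant $c$. There are two even unimodular $\Z_2$-lattices of rank two, with determinants $3$ and $-1\equiv 7$ modulo $8$. Multiplication by a unit preserves each of them. So $c=3$ and $c=7$ give the two remaining forms of \ref{disc}.
\end{proof}

Different elementary polynomials have different exponents $(m,b)$. A preliminary graft turns them into blocks over a common $g$.

\begin{proposition}\label{evenblocks}
Let $n\geq 4$ be even, let $\Lambda$ be an $n$-lattice, and let $J\geq 1$. For a suitable $g$, there exist blocks $B_1,\dots,B_s$ and $B_0^1,\dots,B_0^J$ over $g$ such that:

1) $\Lambda(B_1)\oplus\dots\oplus\Lambda(B_s)\sim\Lambda$;

2) the $B_0^j$ have a common base, and $\Lambda(B_0^j)\simeq\epsilon\Lambda(G_j)\oplus U_0$, where the sign $\epsilon$ and the unimodular lattice $U_0$ do not depend on $j$.
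\end{proposition}

\begin{proof}
Let $G=z_1^m+z_2^b+R$ be elementary. We apply theorem \ref{grafting} for $n=4$, with the variables $z$ in the role of $y$, and two new variables $y_1,y_2$ in the role of $x$.

The polynomial $y_1y_2+G$ is a block over $z_1^m+z_2^b$ with base $y_1y_2$. Indeed, we may give $y_1,y_2$ the weights $1$ and $a-1$, for any $a\geq 2$ prime to $mb$. Let $p\neq q$ be large primes, and set
$$f:=y_1^p+y_2^q+v^{pq-p-q}y_1y_2 .$$
This polynomial is weighted homogeneous of degree $pq$, for the weights $q,p,1$. At a critical point of $f(\cdot,\cdot,1)$ other than $0$, the value is $(1-\frac1p-\frac1q)y_1y_2\neq 0$. So $f$ is a stock of order $\min(p,q)$, with $s=1$ and $c_1=0$. The graft is
$$\widetilde G=z_1^m+z_2^b+y_1^p+y_2^q+v^{pq-p-q}y_1y_2+v^DR\big(z_1/v^{D/m},\,z_2/v^{D/b},\,v\big).$$

Now exchange the roles of the variables again. The formula shows that $\widetilde G+z_3^2+\dots+z_{n-2}^2$ is a block in $n+1$ variables over $g=y_1^p+y_2^q$, with base $z_1^m+z_2^b+z_3^2+\dots+z_{n-2}^2$. By \ref{grafting}, its lattice is the sum of $\epsilon\Lambda(G)$ and of a unimodular lattice. The sign $\epsilon$ depends only on $n$, and the unimodular lattice only on $n,m,b,p,q,D$.

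Apply this to the elementary polynomials which \ref{elementary} provides for $\epsilon\Lambda$, and to $G_1,\dots,G_J$. There are finitely many of them, so we can use the same $p,q$ for all, and the same $D$ for all the $G_j$.
\end{proof}

\subsection*{C. Proof of Theorem \ref{mthm}.}
The implication 1) $\Rightarrow$ 2) is trivial, and 2) $\Rightarrow$ 3) is due to Hamm \cite{Ha}. By section \ref{lat}, and in particular by \ref{skew}, 3), the implication 3) $\Rightarrow$ 1) is a consequence of the following statement.

\begin{theorem}\label{precise}
Let $n\geq 3$ and let $\Lambda$ be a non-exceptional $n$-lattice. There is a polynomial $F$ on $\C^{n+1}$, with an isolated singularity at $0$, such that $M(F)$ is diffeomorphic to $M_\Lambda$, preserving the orientations.
\end{theorem}

\begin{proof}
We first find blocks $B_1,\dots,B_s$ over a common $g$ with $\bigoplus\Lambda(B_i)\sim\Lambda$. Along with them we find a finite family of blocks $B_0^j$ over $g$, with a common base, whose lattices are unimodular and whose boundaries run through the whole of $bP_{2n}$.

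For even $n$, use \ref{evenblocks} with $J\geq|bP_{2n}|$, together with \ref{wall}. For odd $n$, decompose $\Lambda$ as in \ref{skew}, 2). Choose the primes $p$ and $q$ so that they divide none of the integers $m$ which occur. Then use \ref{oddblocks} and \ref{skew}, 1), with $C_1$ and $C_3$ as the blocks $B_0^j$.

Let $F_j$ be the graft of $B_0^j,B_1,\dots,B_s$. We use the same $K$, the same stock (see \ref{stocks}) and the same $D$ for all $j$. By \ref{grafting},
\begin{equation}\label{family}
\Lambda(F_j)\simeq\Lambda(B_0^j)\oplus\Lambda_0,
\end{equation}
where $\Lambda_0\sim\Lambda$ does not depend on $j$. By \ref{wall}, there is a $\Sigma\in bP_{2n}$ such that
$$M(F_j)=M_\Lambda\,\#\,\Sigma\,\#\,M(B_0^j)\qquad\text{for all }j.$$
It remains to choose $j$ with $M(B_0^j)=-\Sigma$.
\end{proof}

Any alternating form has a non-exceptional refinement $\psi$. So for every $n\geq 3$, each manifold satisfying condition 3) of theorem \ref{mthm} has the homology of some $M(F)$.

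\section{Five-manifolds and contact structures}\label{contact}

\subsection*{A. Simply connected $5$-manifolds.}
Denote by $M_m$ the simply connected spin $5$-manifold with $H_2=(\Z/m)^2$, and by $X_\infty$ the non-trivial $S^3$-bundle over $S^2$. By the classification of Smale \cite{Sm} and Barden \cite{Ba}, the following are equivalent for a closed simply connected $5$-manifold (see \cite{Ge}): it is almost contact; $W_3=0$; it is a connected sum of manifolds $M_m$, of copies of $S^2\times S^3$, and of at most one copy of $X_\infty$.

Hypersurface boundaries are spin. To reach $X_\infty$ we contract a curve.

\begin{proposition}\label{curve}
Let $F_1,\dots,F_s$, with $s\geq 0$, define isolated singularities in $\C^4$, each of which contains a smooth curve through $0$. For every large integer $e$ there is a normal isolated singularity $(\X,x)$ such that
$$M(\X)\simeq M(F_1)\,\#\cdots\#\,M(F_s)\,\#\,V_e ,$$
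where $V_e=S^2\times S^3$ for $e$ even and $V_e=X_\infty$ for $e$ odd. Moreover, $c_1(\xi(\X))$ is $3e-2$ times a primitive class.
\end{proposition}

\begin{proof}
Choose coordinates $(t,w_1,w_2,w_3)$ in which the given curve on $\{F_i=0\}$ is the $t$-axis, so that $F_i(t,0)=0$. Let $K$ be such that all the $F_i$ are $K$-determined.

Let $\mathcal{E}$ be the total space of $\mathcal{O}(-e)^{\oplus 3}$ over $\PP^1$, with zero section $C$ and fiber coordinates $w$. Consider on $\mathcal{E}$ the functions
$$\Theta=\sum_{1\leq|\kappa|\leq K}\varphi_\kappa w^\kappa,\qquad\varphi_\kappa\in H^0(\PP^1,\mathcal{O}(e|\kappa|)).$$
Fix distinct points $c_1,\dots,c_s\in C$. For large $e$ we can choose $\Theta$ with the same $K$-jet at $c_i$ as $F_i$, and such that the three linear coefficients have no common zero outside the $c_i$.

Near $C$, the hypersurface $\mathcal{Y}=\{\Theta=0\}$ is then singular only at the $c_i$, where it is isomorphic to $\{F_i=0\}$. In particular it is normal. The curve $C$ can be contracted in $\mathcal{E}$, hence in $\mathcal{Y}$. This gives a normal isolated singularity $(\X,x)$. Its boundary $M$ bounds a regular neighborhood $\mathcal{N}$ of $C$ in $\mathcal{Y}$.

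If $s=0$, then $M$ is an $S^3$-bundle over $S^2$. Otherwise, remove from $\mathcal{N}$ small conical neighborhoods of the $c_i$. This leaves a cobordism $Z$ from $\bigsqcup M(F_i)$ to $M$. It is obtained from a collar by attaching $(C\setminus s\text{ discs})\times D^4$, that is, $s-1$ handles of index $1$ and one handle of index $2$. So $M$ comes from the simply connected manifold $\#_iM(F_i)$ by surgery on a circle. Such a surgery is a connected sum with an $S^3$-bundle over $S^2$.

Seen from $M$, the cobordism $Z$ has handles of indices $4$ and $5$ only, so $H_2(M)\simeq H_2(Z)$. Since $H_1(M(F_i))=0$, this group maps onto $H_2(\mathcal{N})=\Z[C]$. Hence the generator of $H^2(\mathcal{N})$ restricts to a primitive class on $M$. The same is clear for $s=0$.

By adjunction, $K_{\mathcal{Y}}\cdot C=K_{\mathcal{E}}\cdot C=3e-2$. This gives the statement about $c_1$. Reducing modulo $2$, we see that $M$ is spin exactly when $e$ is even, which identifies the bundle.
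\end{proof}

\begin{proof}[Proof of Theorem \ref{five} and of Theorem \ref{many}, 2)]
A Milnor fillable manifold is contact, so the condition in \ref{five} is necessary. Conversely, let $M$ be simply connected and almost contact. If $b_2(M)=0$, then $M$ is a connected sum of manifolds $M_m$, or a sphere. It is then of the form $M_\Lambda$, with $\Lambda$ a sum of planes $P_m$, and theorem \ref{precise} applies.

Suppose that $b_2(M)>0$. Then $M=M'\,\#\,V$, where $V$ is one of the two $S^3$-bundles over $S^2$, and $M'$ is a connected sum of manifolds $M_m$ and $S^2\times S^3$.

The manifold $S^2\times S^3$ bounds the quadric cone, which contains a line. By \ref{oddblocks}, $M_m$ bounds the singularity $B_{m,r}$ with $n=3$. This singularity contains the smooth curve
$$x_1=0,\qquad y_1=y_2=t,\qquad v=t^{p-2}u(t),$$
where $u(t)$ solves $1+t^{q-p}+u+t^{r(p-2)-p}u^r=0$ near $u=-1$.

By \ref{curve}, every large $e$ of the right parity gives a singularity with boundary $M$. The resulting contact structures are distinguished by the divisibility of $c_1$.
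\end{proof}

\subsection*{B. Infinitely many contact structures for even $n$.}
Let $n=2k\geq 4$. The coefficient of $p_k$ in the Hirzebruch polynomial $L_k$ is
$$s_k=(2^{2k}-2)\,\zeta(2k)/\pi^{2k}.$$
It satisfies $0<s_k<1/3$ for $k\geq 2$. The next lemma is a form of Morita's invariant \cite{Mo}. We include the short proof.

\begin{lemma}\label{morita}
Let $F$ and $F'$ be isolated singularities on $\C^{n+1}$ with isomorphic contact boundaries. Then
$$|\sign\Lambda(F)-\sign\Lambda(F')|=2s_k\,|\mathrm{rk}\,\Lambda(F)-\mathrm{rk}\,\Lambda(F')| .$$
\end{lemma}

\begin{proof}
Replacing $F'$ by its complex conjugate if necessary, we may assume that the isomorphism preserves the coorientations. By Gray's theorem, the Milnor fibers $W$ and $W'$ then have the same contact boundary $(M,\xi)$.

Let $Z=W\cup_M(-W')$. Glue the complex bundles $TW$ and $TW'$ along $\xi\oplus\C$. We get a complex bundle $\mathcal{V}$ on $Z$, stably isomorphic to $TZ$ as a real bundle. The outward normal gives a section of $\mathcal{V}$ without zeros along $M$, so
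$$c_n(\mathcal{V})[Z]=\chi(W)-\chi(W')=\mathrm{rk}\,\Lambda(F)-\mathrm{rk}\,\Lambda(F').$$
The Chern classes of $\mathcal{V}$ vanish on $W$ and on $W'$, hence all their products vanish on $Z$. Therefore $p_k(Z)=\pm2c_n(\mathcal{V})$, and the other Pontryagin numbers are zero. The signature theorem and the additivity of the signature finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{many}, 1)]
Run the proof of \ref{precise} with $J=I\cdot|bP_{2n}|$, for an arbitrary integer $I\geq 1$. Then $I$ of the singularities $F_j$ have boundary $M$.

By \eqref{family} and \ref{evenblocks}, the lattices $\Lambda(F_j)$ and $\Lambda(F_{j'})$ differ in signature by $8|j-j'|$ and in rank by $12|j-j'|$. Since $2s_k\neq 2/3$, lemma \ref{morita} shows that their contact boundaries are not isomorphic for $j\neq j'$. So $M$ carries at least $I$ different Milnor fillable contact structures, for every $I$.
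\end{proof}

\section{Concluding remarks}\label{persp}

Grafting needs three variables besides $v$: at least one to separate the blocks, and two with coprime exponents to make the stock homologically invisible. This is why it says nothing about surfaces, where connected sums are in fact excluded.

We end with three questions.

\smallskip

\textbf{Question 1.} Let $n$ be odd and different from $3,7$. Which exceptional lattices $\Lambda$ give boundaries of hypersurface singularities?

\smallskip

By theorem \ref{grafting}, suitable blocks with lattices equivalent to $P^1_m$, for all $m$ divisible by $4$, would remove the extra hypothesis from theorem \ref{mthm}.

\smallskip

\textbf{Question 2.} For odd $n\geq 3$, does every $M(F)$ carry infinitely many Milnor fillable contact structures?

\smallskip

Here the homotopy class of the contact structure takes only finitely many values on hypersurface boundaries, so invariants like those of \cite{Us} seem to be needed.

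\smallskip

\textbf{Question 3.} Is there an $(n-2)$-connected Milnor fillable $(2n-1)$-manifold which bounds no parallelizable manifold? In particular, can a homotopy sphere outside $bP_{2n}$ be Milnor fillable?

\smallskip

For even $n\geq 4$, a negative answer to the first part would turn theorem \ref{mthm} into a classification of all the highly connected Milnor fillable manifolds.

\end{document}
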